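\documentclass{article}
\usepackage[letterpaper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Bounding the number of intersections of curves\\ with many touchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two curves in the plane touch if they have exactly one common point and do not cross there. Pach, Rubin, and Tardos conjectured that $n$ curves in general position with $dn$ touchings have $\Omega(dn\log d)$ intersection points, which would be best possible. They proved this with $(\log\log d)^{1/504}$ in place of $\log d$. We prove it with $\log d/(\log\log d)^3$, and so establish the conjecture up to a factor $(\log\log d)^3$. As a consequence, we reduce the error term in the Richter--Thomassen bound for pairwise intersecting closed curves.
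\end{abstract}

\section{Introduction}

A \emph{curve} is a Jordan arc or a closed Jordan curve in the plane. A finite family of curves is in \emph{general position} if any two of them have finitely many common points and no three have a common point. A \emph{touching} is a point that is the only common point of two curves and at which they do not cross. For a family of $n$ curves, we write $T$ for the number of touchings, $X$ for the number of all intersection points, and $d:=T/n$. Logarithms are binary.

If no two curves cross, then the touching pairs form a planar graph, and $d<3$. By the Crossing Lemma, a drawing of a graph with far more edges than vertices has far more crossings than edges. Pach, Rubin, and Tardos~\cite{PRT} found an analogue for curves: as $d$ grows, so does $X/T$. They conjectured \cite[Conjecture~1]{PRT} that every family in general position satisfies
\begin{equation}\label{eq:conj}
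X=\Omega(T\log d).
\end{equation}
In this paper, we prove a lower bound that differs from \eqref{eq:conj} by a power of $\log\log d$.

\subsection*{Previous results and related work}

The problem goes back to Richter and Thomassen~\cite{RT95}, who conjectured that $n$ pairwise intersecting closed curves in general position have at least $(1-o(1))n^2$ intersection points. Salazar~\cite{Sal} proved this when each pair has a bounded number of common points, and Mubayi~\cite{Mub} obtained $(4/5-o(1))n^2$ in general.

Fox, Frati, Pach, and Pinchasi~\cite{FFPP} considered two families of two-way infinite $x$-monotone curves, one lying entirely above the other. They proved a logarithmic lower bound on $X/T$ in this setting and gave a construction showing that \eqref{eq:conj} cannot be improved. For an arbitrary family of two-way infinite $x$-monotone curves, Pach, Rubin, and Tardos~\cite{PRT16} showed that $X/T=\Omega(\sqrt{\log d/\log\log d})$. Later~\cite{PRT}, they proved that
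\[
X/T=\Omega\big((\log\log d)^{1/504}\big)
\]
for all families, and that $X/T=\Omega((\log\log n)^{1/12})$ for pairwise intersecting closed curves. The latter bound settled the Richter--Thomassen conjecture. To our knowledge, these are the best bounds known.

Our labeling resembles the method of Camacho, Fern\'andez-Merchant, Jeli\'c Milutinovi\'c, Kirsch, Kleist, Matson, and White~\cite{CFJ} for drawings with vertices on three circles, which builds on~\cite{RT97}. The edges from a vertex to another circle cut the plane into regions. They label the vertex by the place where one distinguished region meets that circle, and they read off the crossings by comparing labels. We label touchings in a similar manner: the two curves leaving a touching cut out a region, and its label is the arc in which this region meets a surrounding circle.

Several ingredients have earlier sources. Counting pairs of curves that cross twice, at many scales, and the use of separators both appear in~\cite{PRT}. Pach and Sharir~\cite{PS} showed that $s$ two-way infinite $x$-monotone curves that pairwise meet at most once have $O(s\log s)$ touchings, which is tight. Lemma~\ref{lem:count} below extends their upper bound. Its proof sums logarithms as in the analysis of splay trees~\cite{ST}, and our sampling arguments follow Clarkson and Shor~\cite{CS}.

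\subsection*{Our results.}

\begin{theorem}\label{th:main}
There is a constant $c_0>0$ such that every family of curves in general position with $d=T/n\ge4$ satisfies
\[
X\ \ge\ c_0\,T\,\frac{\log d}{(\log\log d)^3}.
\]
\end{theorem}

This falls short of \eqref{eq:conj} by the factor $(\log\log d)^3$, and we do not prove the conjecture itself. The theorem improves all three bounds of~\cite{PRT16,PRT} quoted above, for the respective ranges of $d$ (see Section~\ref{sec:RT} for the last one). It also determines the correct power of the logarithm. Let $\varphi(d)$ be the infimum of $X/T$ over all families in general position with at least $d$ times as many touchings as curves.

\begin{corollary}\label{cor:phi}
As $d\to\infty$, we have $\Omega\big(\log d/(\log\log d)^3\big)\le\varphi(d)\le O(\log d)$. In particular, $\varphi(d)=(\log d)^{1+o(1)}$.
\end{corollary}

Finally, in the Richter--Thomassen bound, the results of~\cite{PRT} give the error term $O(n^2/(\log\log n)^{1/12})$. We replace it as follows.

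\begin{corollary}\label{cor:RT}
Any $n$ pairwise intersecting closed curves in general position have at least $n^2-O\big(n^2(\log\log n)^3/\log n\big)$ intersection points.
\end{corollary}

\subsection*{Organization}
In Section~\ref{sec:tools}, we define the labels and use them to bound the number of touchings among arcs that end on a few circles. In Section~\ref{sec:main}, we apply this bound at many scales to prove Theorem~\ref{th:main} and Corollary~\ref{cor:phi}. Section~\ref{sec:RT} proves Corollary~\ref{cor:RT}, and Section~\ref{sec:open} lists open problems.

\section{Tools for counting the number of touchings}\label{sec:tools}

We work on the sphere. A family in general position is \emph{normal} if it consists of polygonal arcs, no endpoint lies on another arc, and every intersection point is a crossing or a touching. It suffices to prove Theorem~\ref{th:main} for normal families. Indeed, the union of the curves is a finite plane graph, so we may take it to be polygonal. We open each closed curve at a point that lies on no other curve. If an arc ends on another one, we prolong it slightly without creating a crossing. Then we pull the arcs apart at every intersection point that is neither a crossing nor a touching. This preserves $n$ and $T$ and does not increase $X$. From now on, all families are normal. To \emph{erase} a touching is to pull its two arcs apart near that point.

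The touchings on an arc divide it into open \emph{segments}. For distinct arcs $a$ and $b$, let $m(a,b)$ be the number of pairs consisting of a segment of $a$ and a segment of $b$ that cross each other. The \emph{excess} of the family is
\[
E:=\sum_{\{a,b\}}\max\{m(a,b)-1,\,0\}.
\]
Erasing touchings or deleting arcs only merges segments, so it does not increase any value $m(a,b)$.

A family is \emph{grounded on $h$ circles} if there are at most $h$ pairwise disjoint closed topological discs such that every arc has both endpoints on their boundaries and is otherwise disjoint from the discs. We call these boundaries the \emph{circles}. For $h=1$, the arcs lie in the complementary disc $\Delta$, and we call them \emph{chords}.

\subsection{Defining the labels}

Consider $s$ chords of $\Delta$, each of which is oriented and colored red or blue. A touching $t$ is \emph{standard} if it is formed by a red chord $a$ and a blue chord $b$ that run in the same direction at $t$, with $b$ on the right of $a$. The point $t$ divides each of the two chords into a \emph{backward branch} and a \emph{forward branch}.

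Since $t$ is the only common point of $a$ and $b$, the two forward branches form a simple arc that splits $\Delta$ into two regions. One of them lies to the right of the forward branch of $a$ and to the left of the forward branch of $b$. We call it the \emph{wedge} $W(t)$. The \emph{label} $J(t)$ is the arc of the circle that lies on the boundary of $W(t)$. The endpoints of the chords divide the circle into $2s$ gaps, and we write $|J(t)|$ for the number of gaps in $J(t)$. Thus
\[
1\le |J(t)|\le 2s.
\]

\subsection{Counting touchings using labels}

The following lemma compares the label of a touching with the labels of its two successors.

\begin{lemma}\label{lem:labels}
Suppose that all touchings are standard and that $m(a,b)\le1$ for every red chord $a$ and blue chord $b$. Let $t$ be a touching of a red chord $a$ and a blue chord $b$. Suppose that the next touching along $a$ is $u$, formed with $b'$, and that the next touching along $b$ is $v$, formed with $a'$. Let $\sigma$ be the segment of $a$ from $t$ to $u$, and let $\tau$ be the segment of $b$ from $t$ to $v$. Then at least one of the following holds:
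\begin{enumerate}
\item[(i)] $|J(u)|+|J(v)|\le|J(t)|$;
\item[(ii)] two different segments of $a'$ cross $\sigma$;
\item[(iii)] two different segments of $b'$ cross $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=W(t)$. Let $a^*$ be the part of $a$ after $u$, and let $b^*$ be the part of $b$ after $v$. The boundary of $W$ consists, in cyclic order, of
\[
t,\ \sigma,\ u,\ a^*,\ J(t),\ b^*,\ v,\ \tau .
\]
Since $u$ and $v$ are standard, both branches of $b'$ at $u$ and both branches of $a'$ at $v$ start into $W$. Let $\beta$ be the path that follows $b'$ forward from $u$ until it first returns to $\partial W$. Let $\alpha$ be the path that follows $a'$ forward from $v$ until it first returns to $\partial W$. The chord $b'$ meets $a$ only in $u$, and $a'$ meets $b$ only in $v$. Moreover, the backward branch of $b'$ leaves $u$ between $\sigma$ and $\beta$, and the backward branch of $a'$ leaves $v$ between $\tau$ and $\alpha$.

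Suppose first that $\alpha$ ends on $\sigma$. Then $\alpha$, $\tau$, and an initial part of $\sigma$ bound a region $Q\subset W$ whose closure misses the circle. The backward branch of $a'$ starts into $Q$ and reaches the circle, so it meets $\partial Q$ again. It cannot meet $\alpha$ or $b$, so it crosses $\sigma$. Thus $a'$ crosses $\sigma$ both before and after $v$, and (ii) holds. Symmetrically, if $\beta$ ends on $\tau$, then (iii) holds.

We may now assume that $\alpha$ ends on $a^*\cup J(t)$ and $\beta$ ends on $J(t)\cup b^*$. We claim that $\alpha$ and $\beta$ are disjoint. Otherwise, let $z$ be the first point of $\alpha$ on $\beta$. It lies in the interior of $W$. The segments $\sigma$ and $\tau$, together with the parts of $\beta$ and $\alpha$ up to $z$, bound a region $Q\subset W$ whose closure misses the circle. Both backward branches start into $Q$.

The backward branch of $b'$ misses $a'$. Indeed, a common point would be separated from $z$ on $b'$ by the touching $u$, giving $m(a',b')\ge2$. Likewise, the backward branch of $a'$ misses $b'$. Therefore the backward branch of $b'$ first returns to $\partial Q$ on $\tau$, and the backward branch of $a'$ first returns to $\partial Q$ on $\sigma$. We obtain a path in $Q$ from $u$ to $\tau$ and a disjoint path in $Q$ from $v$ to $\sigma$. Their ends alternate on $\partial Q$, which is impossible. This proves the claim.

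By the claim, as we walk along $a^*$, $J(t)$, and $b^*$ from $u$ to $v$, we meet the end of $\beta$ before the end of $\alpha$. This forces both ends to lie on $J(t)$. Hence $\beta$ and $\alpha$ are the entire forward branches, and $J(u)$ and $J(v)$ are disjoint subarcs of $J(t)$. So (i) holds.
\end{proof}

\subsubsection{Counting touchings involving one circle}

\begin{lemma}\label{lem:count}
Consider $s$ oriented and colored chords with excess $E$. If all touchings are standard and $m(a,b)\le1$ for every red chord $a$ and blue chord $b$, then $T\le(s+2E)\log(4s)$.
\end{lemma}

\begin{proof}
Call a touching $t$ \emph{regular} if it has successors $u$ and $v$ on both of its chords and (i) of Lemma~\ref{lem:labels} holds. Let $I$ be the number of touchings that are not regular. At most $s$ of them are last on one of their chords, and each of the others satisfies (ii) or (iii).

A touching that satisfies (ii) is determined by its segment $\sigma$. Fix two red chords $a$ and $a'$, and let $m=m(a,a')$. At most $m/2$ segments of $a$ are crossed by two segments of $a'$, and vice versa. So this pair accounts for no such touching if $m\le1$, and for at most $m\le2(m-1)$ otherwise. The same holds for blue pairs and (iii). Hence $I\le s+2E$.

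Put $\lambda(t)=\log|J(t)|$, so that $0\le\lambda(t)\le\log(2s)$. For regular $t$, (i) gives $|J(u)|\,|J(v)|\le|J(t)|^2/4$, that is,
\begin{equation}\label{eq:drop}
2\le\big(\lambda(t)-\lambda(u)\big)+\big(\lambda(t)-\lambda(v)\big).
\end{equation}
The map $t\mapsto u$ is injective on the regular touchings, so its image misses exactly $I$ touchings. The sum of $\lambda(t)-\lambda(u)$ over all regular $t$ is therefore at most $I\log(2s)$. The same holds for $v$. Summing \eqref{eq:drop} gives $T-I\le I\log(2s)$, as required.
\end{proof}

We next remove the assumptions on colors and orientations.

\begin{lemma}\label{lem:chords}
Any $s$ chords with excess $E$ have at most $320(s+E)\log^2(4s)$ touchings.
\end{lemma}

\begin{proof}
Call two chords $a$ and $b$ \emph{partners} if $m(a,b)\ge2$. Let $w(a)$ be one plus the number of partners of $a$. Then $1\le w(a)\le s$ and $\sum_a w(a)\le s+2E$. For each power of two $D$ with $1\le D\le s$, let $V_D$ be the set of chords with $w\ge D$. Let $T_D$ be the number of touchings whose chords $a$ and $b$ satisfy $D\le\min\{w(a),w(b)\}<2D$. Note that $D|V_D|\le s+2E$.

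Fix $D$ and put $p=1/(4D)$. Select each chord of $V_D$ with probability $p$ and give it a random color and a random orientation, with all choices independent. Delete every selected blue chord that has a selected partner. Then erase all touchings that are not standard. The resulting family satisfies the assumptions of Lemma~\ref{lem:count}. Its expected size is at most $p|V_D|$, and its expected excess is at most $p^2E$.

Consider a touching counted by $T_D$, formed by $a$ and $b$ with $w(b)<2D$. With probability $p^2/16$, both chords are selected, $a$ is red, $b$ is blue, and the touching is standard. Since $a$ is not a partner of $b$, the event that no partner of $b$ is selected is independent of this. It has probability at least $1-2Dp=1/2$. Taking expectations in Lemma~\ref{lem:count} gives
\[
\frac{p^2}{32}\,T_D\le\big(p|V_D|+2p^2E\big)\log(4s).
\]
Thus $T_D\le32(4s+10E)\log(4s)$. There are at most $\log(4s)$ values of $D$, and the lemma follows.
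\end{proof}

\subsubsection{Counting touchings involving several circles}

\begin{theorem}\label{th:circles}
For every $h\ge1$ there is a constant $C_h$ such that any $s$ arcs grounded on $h$ circles, with excess $E$, have at most $C_h(s+E)\log^2(4s)$ touchings.
\end{theorem}

\begin{proof}
We use induction on $h$, with $C_1=320$ and $C_h=145\,C_{h-1}$. Suppose that every arc has both ends on one circle and that touching arcs always use the same circle. Then we apply Lemma~\ref{lem:chords} to the arcs of each circle separately and add the results.

Otherwise, some simple path $\gamma$ joins two different circles and lies in a single arc or in the union of two touching arcs. Delete these one or two arcs, which costs at most $2s$ touchings. Thicken $\gamma$ to a thin strip. Together with the two discs that it joins, the strip forms one disc. It cuts the remaining arcs into subarcs, and we keep those that contain a touching. The new family is grounded on $h-1$ circles. Let $s'$ be its size and $E'$ its excess.

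Between two consecutive kept subarcs of an arc $a$, some segment of $a$ crosses a deleted arc. Hence $a$ yields at most $1+\sum_g m(a,g)$ kept subarcs, where $g$ ranges over the deleted arcs. This gives $s'\le3s+E$.

Now take the segments as they are after the deletion and before the cutting. Each of them contains at most two new segments, and these lie on different new arcs. So a pair of arcs with $m\le1$ contributes nothing to $E'$, and a pair with $m\ge2$ contributes at most $4m\le8(m-1)$. Therefore $E'\le8E$.

Finally, each arc has at most $s$ segments, so $E\le s^4$ and $\log(4s')\le4\log(4s)$. By induction,
\[
T\le 2s+C_{h-1}\cdot9(s+E)\cdot16\log^2(4s)\le C_h(s+E)\log^2(4s).\qedhere
\]
\end{proof}

\section{Bounding the number of intersections---\\Proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:phi}}\label{sec:main}

We first prove the lower bound and then recall the upper bound.

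\subsection{Lower bound}

We cut the curves into short pieces at a sequence of scales. At each scale, Theorem~\ref{th:circles} shows that many pairs of pieces cross repeatedly, and the repetitions found at different scales are different.

\subsubsection{Cutting the curves}

We use the following theorem of Klein, Mozes, and Sommer on divisions with few holes.

\begin{theorem}[\cite{KMS}]\label{th:KMS}
Let $G$ be a plane triangulation with $N$ vertices, and let $R\le N$ be at least a suitable absolute constant. Then the edges of $G$ can be covered by $O(N/R)$ connected subgraphs, called regions, with the following properties. Each region has $O(R)$ vertices. Of these, $O(\sqrt R)$ are boundary vertices, that is, they also belong to another region. The boundary vertices of a region lie on $O(1)$ of its faces, called holes. All implied constants are absolute.
\end{theorem}

\begin{lemma}\label{lem:division}
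There is an integer $c\ge2$ with the following property. Let $r\ge c$, and consider a normal family in which every arc contains more than $cr^2$ intersection points. Then there is a set $Z$ of at most $cX/r$ points on the arcs, none of them an intersection point, that cuts the arcs into subarcs called strands. The strands can be partitioned into groups so that:
\begin{enumerate}
\item[(i)] strands that cross or touch belong to the same group;
\item[(ii)] each group has at most $cr$ strands;
\item[(iii)] in each group, the strands with both ends in $Z$ are grounded on $c$ circles.
\end{enumerate}
In particular, each strand contains at most $cr$ touchings.
\end{lemma}

\begin{proof}
Form the plane graph whose vertices are the intersection points and the endpoints of the arcs. Subdivide each edge once to make it simple, and add edges to obtain a triangulation with $O(X)$ vertices. Apply Theorem~\ref{th:KMS} with $R=r^2$. There are $O(X/r)$ boundary vertices in total. Around each boundary vertex $x$ take a tiny disc $B_x$, and let $Z$ consist of the points where the arcs cross the boundaries of these discs. Each disc contributes at most four points.

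The one or two strands inside a disc $B_x$ form a group, with circle $\partial B_x$. Every other strand avoids all boundary vertices, so it lies in some region. We assign it to such a region, and the strands assigned to a region form a group. A vertex that is not a boundary vertex belongs to only one region, so (i) holds.

For $c$ large, no arc lies entirely in one region, since it has too many intersection points. Hence each strand of a region has an end on $\partial B_x$ for one of the $O(r)$ boundary vertices $x$ of that region. This gives (ii).

For (iii), assign each boundary vertex of the region to one hole on which it lies. Inside each hole, join the discs $B_x$ assigned to it by a thin thickened star. This produces $O(1)$ disjoint closed discs. The strands of the group meet them only in their ends, and every end that belongs to $Z$ lies on one of them.

The last statement follows from (i) and (ii), because two strands touch at most once.
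\end{proof}

\subsubsection{Counting repeated crossings at one scale}

Consider a normal family of $n$ arcs in which every arc contains at least $\delta\ge2$ touchings. Then $n\le2T/\delta$. Let $c$ be as in Lemma~\ref{lem:division}, and let $C=C_c$ be as in Theorem~\ref{th:circles}. Let $K_0$ be a sufficiently large constant, depending only on $c$ and $C$. Put
\[
K:=\max\{X/T,\,K_0\}\qquad\text{and}\qquad r_\ell:=K^{4\ell+4},
\]
and let $L$ be the largest integer with $r_L\le\delta^{1/3}$. For $0\le\ell\le L$ we have $c r_\ell^2<r_\ell^3\le\delta$. So Lemma~\ref{lem:division} applies with $r=r_\ell$. It gives a set $Z_\ell$, whose strands we call \emph{$\ell$-strands}.

The points of $Z_\ell\cup Z_{\ell+1}\cup\dots\cup Z_L$ cut the arcs into subarcs that we call \emph{$\ell$-pieces}. Each $\ell$-piece lies in an $\ell$-strand, so it contains at most $cr_\ell$ touchings. Let $Y_\ell$ be the number of pairs of $\ell$-pieces that cross each other. Clearly $Y_\ell\le X$.

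For $\ell\ge1$, each $(\ell-1)$-piece lies in one $\ell$-piece. For two $\ell$-pieces $a$ and $b$, let $\mu(a,b)$ be the number of crossing pairs consisting of an $(\ell-1)$-piece in $a$ and an $(\ell-1)$-piece in $b$. Then
\begin{equation}\label{eq:Y}
Y_{\ell-1}-Y_\ell=\sum_{\{a,b\}}\max\{\mu(a,b)-1,\,0\}.
\end{equation}

\begin{lemma}\label{lem:scale}
For $1\le\ell\le L$, we have $Y_{\ell-1}-Y_\ell\ge T/(72\,C\log^2K)$.
\end{lemma}

\begin{proof}
Call an $\ell$-strand \emph{clean} if both of its ends are in $Z_\ell$ and it has no point of $Z_{\ell+1}\cup\dots\cup Z_L$ in its interior. A clean strand is an $\ell$-piece. There are at most $|Z_\ell|\le cKT/r_\ell$ clean strands. There are at most $2n+2cKT/r_{\ell+1}$ other $\ell$-strands, and the number of touchings on them is at most
\[
cr_\ell\left(\frac{4T}{\delta}+\frac{2cKT}{r_{\ell+1}}\right)
\le\left(\frac{4c}{K^8}+\frac{2c^2}{K^3}\right)T\le\frac T2 .
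\]
So at least $T/2$ touchings are formed by two clean strands.

Put $p=K^2/r_\ell$ and $s_0=4cK^2+2$. Select each clean strand independently with probability $p$. Among the selected strands, erase a touching $t$ if
\begin{enumerate}
\item[(a)] its group has more than $s_0$ selected strands, or
\item[(b)] one of the two $(\ell-1)$-pieces through $t$ is crossed by a selected strand.
\end{enumerate}
Let $T'$ be the number of touchings that remain. We bound its expectation from both sides.

Fix a touching $t$ of two clean strands, and condition on both being selected. The expected number of other selected strands in the group is at most $pcr_\ell=cK^2$. By Markov's inequality, (a) has probability at most $1/4$. Let $\kappa(t)$ be the number of crossings on the two $(\ell-1)$-pieces through $t$. Each of these crossings involves a third strand, because the two strands of $t$ do not cross. So (b) has probability at most $p\,\kappa(t)$.

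Every crossing lies on two $(\ell-1)$-pieces, each with at most $cr_{\ell-1}$ touchings. Hence $\sum_t\kappa(t)\le2cr_{\ell-1}KT$, and
\begin{equation}\label{eq:low}
\mathbb E\,T'\ \ge\ p^2\left(\frac38T-2cp\,r_{\ell-1}KT\right)
=p^2T\left(\frac38-\frac{2c}{K}\right)\ \ge\ \frac{p^2T}{4}.
\end{equation}

For the other direction, consider an $(\ell-1)$-piece that lies on a selected strand and is crossed by another one. By (b), it has no remaining touching, so it lies within a single segment. Therefore $m(a,b)\le\mu(a,b)$ for any two selected strands $a$ and $b$. By \eqref{eq:Y}, the expected sum of the excesses of the selected families in all groups is at most $p^2(Y_{\ell-1}-Y_\ell)$. The expected number of selected strands is at most $pcKT/r_\ell=p^2cT/K$.

We apply Theorem~\ref{th:circles} to each group with at most $s_0$ selected strands. By (a), the other groups have no remaining touchings. Since $4s_0\le K^3$, we get
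\begin{equation}\label{eq:up}
\mathbb E\,T'\ \le\ 9C\log^2K\cdot p^2\left(\frac{cT}{K}+Y_{\ell-1}-Y_\ell\right).
\end{equation}
For $K_0$ large we have $9Cc\log^2K\le K/8$. Comparing \eqref{eq:low} and \eqref{eq:up} then gives $T/8\le9C\log^2K\,(Y_{\ell-1}-Y_\ell)$.
\end{proof}

\subsubsection{Summing over the scales}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Start with a normal family and put $\delta=d/2$. Repeatedly delete an arc that has fewer than $\delta$ touchings. This removes fewer than half of the touchings and does not increase $X$. So it suffices to bound $X/T$ for the remaining family, to which the previous subsection applies.

If $L\ge1$, then Lemma~\ref{lem:scale} gives
\[
KT\ \ge\ X\ \ge\ Y_0-Y_L\ \ge\ \frac{LT}{72\,C\log^2K}.
\]
Thus $L\le72\,CK\log^2K$, which is also true if $L\le0$. By the maximality of $L$, we have $\delta^{1/3}<K^{4L+8}$. Consequently,
\[
\log\delta<12(L+2)\log K=O(K\log^3K).
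\]
Either $K\ge\log d$, or $\log K\le\log\log d$. In both cases $K=\Omega(\log d/(\log\log d)^3)$. Since $X\ge T$, we have $X/T\ge K/K_0$, and the theorem follows.
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Corollary~\ref{cor:phi}]
The lower bound follows from Theorem~\ref{th:main}, because $\log x/(\log\log x)^3$ is increasing for large $x$. For every $k$, Fox, Frati, Pach, and Pinchasi~\cite{FFPP} constructed two families of $k$ curves, in general position and with $O(k^2\log k)$ intersection points in total, such that each curve of the first family touches each curve of the second. Taking $k=\lceil2d\rceil$ gives $\varphi(d)=O(\log d)$.
\end{proof}

\section{Connection to the Richter--Thomassen conjecture}\label{sec:RT}

Consider $n$ pairwise intersecting closed curves in general position. Two closed curves cannot have a crossing as their only common point. Hence
\begin{equation}\label{eq:RT}
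X\ge2\binom n2-T .
\end{equation}
If $T\le n^{3/2}$, then \eqref{eq:RT} gives $X/T=\Omega(\sqrt n)$. If $T>n^{3/2}$, then $\sqrt n<d<n$, and Theorem~\ref{th:main} applies. In both cases,
\begin{equation}\label{eq:RT2}
X=\Omega\left(T\,\frac{\log n}{(\log\log n)^3}\right).
\end{equation}
This improves the factor $(\log\log n)^{1/12}$ of~\cite{PRT}.

\begin{proof}[Proof of Corollary~\ref{cor:RT}]
We may assume that $X\le n^2$. Then \eqref{eq:RT2} gives $T=O(n^2(\log\log n)^3/\log n)$, and the claim follows from \eqref{eq:RT}.
\end{proof}

\section{Conclusion and open problems}\label{sec:open}

We have shown that the least possible ratio of intersection points to touchings is $(\log d)^{1+o(1)}$. The proof labels each touching by an arc of a circle, compares the labels of consecutive touchings, and sums the resulting bound over many scales. It loses a factor $\log\log d$ in three places: the range of the labels in Lemma~\ref{lem:count}, the sum over $D$ in Lemma~\ref{lem:chords}, and the ratio $K^4$ between consecutive scales. The following questions remain open.
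\begin{itemize}
\item Can all three factors be removed, so that \eqref{eq:conj} holds? We do not know this even for two-way infinite $x$-monotone curves.
\item Can $\log^2(4s)$ be replaced by $\log(4s)$ in Theorem~\ref{th:circles}? By~\cite{PS}, one logarithm is necessary even when $E=0$.
\item Do $n$ pairwise intersecting closed curves in general position always have at least $n^2-O(n)$ intersection points?
\end{itemize}

\end{document}
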